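\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\eps}{\varepsilon}
\newcommand{\seq}{\subseteq}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Generic transformations generate L\'evy groups]{Generic transformations and isometries generate L\'evy groups}
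\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the closed group generated by a generic measure preserving transformation is a L\'evy group. This answers a question of Glasner and Weiss from 2005. The same holds for a generic isometry of the Urysohn space. More generally, given a countable abelian group $\Gamma$, we show in both settings that the closure of a generic action of $\Gamma$ is a L\'evy group if and only if every subgroup $n\Gamma$ is trivial or infinite. The concentrating subgroups can be taken to be finite. The proof starts from the minimal-path construction for extending partial isometries, which we use to impose new relations on a given action.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1983, Gromov and Milman \cite{GM} used concentration of measure on an increasing chain of compact subgroups to show that the unitary group of $\ell^2$ is \emph{extremely amenable}, i.e., its continuous actions on compact spaces all have fixed points. Groups with such a chain are called L\'evy groups. Further examples are the group $L^0(\T)$ of measurable functions from $[0,1]$ to the circle (Glasner \cite{Gl}, and Furstenberg and Weiss), the group $\Aut(\mu)$ of automorphisms of a standard atomless probability space $(X,\mu)$ (Giordano and Pestov \cite{GP}), and the isometry group $\Isom(\U)$ of the Urysohn space (Pestov \cite{Pe}).

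In \cite{GW}, Glasner and Weiss study the closed subgroup $\overline{\langle T\rangle}$ generated by a generic $T\in\Aut(\mu)$. They show that its natural action is whirly, as all ergodic actions of L\'evy groups are, and they ask whether $\overline{\langle T\rangle}$ is itself a L\'evy group. The question is repeated by Melleray and Tsankov \cite[Section 1]{MT}, who prove extreme amenability. Solecki \cite{Sol14} finds a chain of compact subgroups with dense union, but without concentration. A positive answer would have followed from an isomorphism between $\overline{\langle T\rangle}$ and $L^0(\T)$, but Solecki \cite{Sol23} shows that generically there is none.

In this paper, we answer the question of Glasner and Weiss positively. We treat $\Aut(\mu)$ and $\Isom(\U)$ together, and we allow any countable abelian group in place of $\Z$. The relevant definitions are as follows.

\begin{definition}\label{def:main}$~$
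\begin{enumerate}[(1)]
\item A Polish group $H$ is a \textbf{L\'evy group} if it has compact subgroups $K_1\leq K_2\leq\ldots$, with normalized Haar measures $m_j$, such that:
\begin{enumerate}[$(i)$]
\item $\bigcup_j K_j$ is dense in $H$;
\item for any open neighborhood $V$ of the identity and any Borel sets $S_j\seq K_j$, if $\liminf_j m_j(S_j)>0$ then $m_j(VS_j\cap K_j)\to 1$.
\end{enumerate}
\item Given a countable group $\Gamma$ and a Polish group $G$, let $\Hom(\Gamma,G)\seq G^\Gamma$ be the Polish space of homomorphisms. Given $\pi\in\Hom(\Gamma,G)$, let $H_\pi$ be the closure of $\pi(\Gamma)$. A property holds for \textbf{generic} $\pi$ if it holds on a comeager set.
\item An abelian group $\Gamma$ is \textbf{bounded} if $n\Gamma=\{0\}$ for some $n>0$, and \textbf{unbounded} otherwise. It is \textbf{admissible} if, for every $n>0$, the subgroup $n\Gamma$ is trivial or infinite.
\end{enumerate}
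\end{definition}

\begin{example}$~$
\begin{enumerate}[(1)]
\item Unbounded groups are admissible, since $\Gamma$ is bounded as soon as some $n\Gamma$ is finite. This covers $\Z^d$, $\Q$, and $\Q/\Z$. Note that $\Hom(\Z,G)$ is identified with $G$.
\item The group $\bigoplus_\omega\Z/2\Z$ is admissible, while $\Z/4\Z\oplus\bigoplus_\omega\Z/2\Z$ is not. For bounded groups, admissibility is equivalent to condition $(\ast)$ of \cite[Section 2]{MT}.
\end{enumerate}
\end{example}

The strongest earlier results that we know of can now be stated precisely. None of them is used in our proofs.

\begin{fact}\label{fact:old}$~$
\begin{enumerate}[$(a)$]
\item \textnormal{\cite[Theorem 1.4]{MT}} Let $G$ be $\Aut(\mu)$ or $\Isom(\U)$, and let $\Gamma$ be a countable unbounded abelian group. Then $H_\pi$ is extremely amenable for generic $\pi\in\Hom(\Gamma,G)$.
\item \textnormal{\cite{Sol14,Sol23}} For generic $T\in\Aut(\mu)$, the group $\overline{\langle T\rangle}$ contains an increasing sequence of finite-dimensional tori with dense union, and is not isomorphic to $L^0(\T)$.
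\end{enumerate}
\end{fact}

Part $(a)$ is proved by showing that extreme amenability is a $G_\delta$ condition on $\pi$, which holds on a dense set. This does not apply directly to the L\'evy property, since compact subgroups of $H_\pi$ need not survive a perturbation of $\pi$. Our main result, proved in Section \ref{sec:main}, is the following.

\begin{theorem}\label{thm:main}
Let $G$ be $\Aut(\mu)$ or $\Isom(\U)$, and let $\Gamma$ be a countable abelian group.
\begin{enumerate}[$(a)$]
\item If $\Gamma$ is admissible then, for generic $\pi\in\Hom(\Gamma,G)$, $H_\pi$ is a L\'evy group. Moreover, the subgroups $K_j$ can be chosen finite.
\item If $\Gamma$ is not admissible then, for generic $\pi\in\Hom(\Gamma,G)$, $H_\pi$ is not a L\'evy group.
\end{enumerate}
\end{theorem}

The obstruction in part $(b)$ is taken from \cite[Section 2]{MT}, and the new content is part $(a)$. In both groups, the centralizer of a generic element is the closed group it generates (see \cite{CS} and \cite[Theorem 1.6]{MT}). Moreover, Glasner, Tsirelson, and Weiss \cite{GTW} show that if a Borel action of a Polish L\'evy group on a standard Borel space preserves a probability measure, then almost every point is fixed. So the case $\Gamma=\Z$ gives:

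\begin{corollary}
Let $T$ be a generic element of $\Aut(\mu)$ or of $\Isom(\U)$. Then the centralizer $C(T)=\overline{\langle T\rangle}$ is a L\'evy group. In particular, any probability measure preserving Borel action of $C(T)$ on a standard Borel space fixes almost every point.
\end{corollary}

Our starting point is the method for extending partial isometries in Conant \cite[Section 3]{Co}, which goes back to Solecki \cite{Sol05}. There, the archimedean property shows that only finitely many cycles can violate the triangle inequality. Once these are omitted, the minimal-path metric turns a labeled graph into a metric space and preserves all of its symmetries. Applied to quotients of a group action, this argument shows that \emph{any} set of relations can be imposed on the action by a small perturbation, as long as finitely many short relations are avoided. In Section \ref{sec:kernel} we prove this, along with its measure preserving counterpart.

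\begin{theorem}\label{thm:kernel}
Let $G$ be $\Aut(\mu)$ or $\Isom(\U)$, let $\Lambda$ be a countable abelian group, and let $O\seq\Hom(\Lambda,G)$ be open and nonempty. Then there is a finite set $W\seq\Lambda\backslash\{0\}$ such that every subgroup of $\Lambda$ disjoint from $W$ is the kernel of some $\rho\in O$. If $G=\Isom(\U)$, then $\rho$ can be chosen to have bounded orbits.
\end{theorem}

For $\Isom(\U)$, related approximations by finite quotients appear in work of Pestov and Uspenskij \cite{PU} and Rosendal \cite{Ro}. For $\Aut(\mu)$, the statement is a form of the Rokhlin lemma (see \cite{OW}).

Theorem \ref{thm:kernel} allows us to build commuting symmetries in a larger space, and then approximate them inside $H_\pi$. The larger space will be a finite power of the original one, as in the proofs that $L^0(\T)$ and $\Isom(\U)$ are L\'evy groups (\cite{Gl}, \cite{Pe}). We use it to split an element of $H_\pi$ into many small pieces and, when $\Gamma$ is unbounded, to find $n$th roots which are $n$ times shorter than a given element. The roots correct approximate torsion to exact torsion, and this overcomes the difficulty noted after Fact \ref{fact:old}.

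Roots of generic transformations were first obtained by King \cite{Ki}, and Carroy and Melleray \cite{CM} have recently shown that a generic isometry of $\U$ embeds in a flow. In another recent paper, Codenotti and Lupini \cite{CL} prove the L\'evy property for a different family of abelian groups, namely the universal valued groups of Niemiec.

Commutativity is used both to construct roots and to ensure that finitely many finite subgroups generate a finite group. So our methods leave the following open.

\begin{question}
For which countable nilpotent groups $\Gamma$ is $H_\pi$ a L\'evy group for generic $\pi\in\Hom(\Gamma,\Aut(\mu))$?
\end{question}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section, we deduce Theorem \ref{thm:main} from Theorem \ref{thm:kernel}. If $G=\Isom(\U)$, let $(M,d)$ be $\U$. If $G=\Aut(\mu)$, let $(M,d)$ be the measure algebra of $(X,\mu)$, with $d(A,B)=\mu(A\triangle B)$. In each case $M$ is complete and separable, and $G$ is a closed subgroup of $\Isom(M)$ under the topology of pointwise convergence.

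Fix nonempty finite sets $F_1\seq F_2\seq\ldots$ with dense union in $M$, and define
\[
\|g\|_j=\max_{y\in F_j}d(gy,y)\qquad(g\in G).
\]
These functions are continuous, subadditive, invariant under inversion, and nondecreasing in $j$. The sets $\{g:\|g\|_j<\eps\}$ form a neighborhood basis at the identity. \emph{Within an abelian subgroup of $G$, we use additive notation.}

Recall that any isometry between finite subsets of $\U$ extends to an isometry of $\U$, and any isometric embedding into $\U$ of a subspace of a finite metric space extends to the whole space. We also need the following.

\begin{fact}[Kat\v{e}tov \cite{Ka}, Uspenskij \cite{Us}]\label{fact:KU}
For any separable metric space $Y$, there are an isometric embedding $\iota\colon Y\to\U$ and a homomorphism $\theta\colon\Isom(Y)\to\Isom(\U)$ such that $\theta(g)\circ\iota=\iota\circ g$ for all $g\in\Isom(Y)$.
\end{fact}

The first lemma provides the larger space in which new symmetries are built.

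\begin{lemma}\label{lem:power}
Fix $N>0$ and a finite set $F\seq M$. There is a homomorphism $\theta\colon G^N\rtimes\Sym(N)\to G$ such that, for all $y\in F$:
\begin{enumerate}[$(a)$]
\item if $g\in G$ and $gy\in F$, then $\theta(g,\ldots,g)y=gy$;
\item if $w=(g_1,\ldots,g_N)\tau$, with $\tau\in\Sym(N)$, then $d(\theta(w)y,y)=\frac1N\sum_{i=1}^N d(g_iy,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give $M^N$ the metric $\frac1N\sum_i d(y_i,z_i)$, so that $G^N\rtimes\Sym(N)$ acts on it by isometries. Both statements follow if we find an isometric embedding $\iota\colon M^N\to M$ and a homomorphism $\theta$ into $G$ such that $\theta(w)\circ\iota=\iota\circ w$ for all $w$, and $\iota(y,\ldots,y)=y$ for all $y\in F$.

If $M=\U$, apply Fact \ref{fact:KU}. The map $\iota(y,\ldots,y)\mapsto y$, for $y\in F$, extends to an isometry $k$ of $\U$. Replace $\iota$ by $k\iota$ and $\theta$ by $k\theta k^{-1}$.

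If $M$ is the measure algebra, then $M^N$ is the measure algebra of $X\times\{1,\ldots,N\}$ with the product probability measure, and $G^N\rtimes\Sym(N)$ acts on it by automorphisms. An isomorphism between finite subalgebras of two standard atomless probability algebras extends to an isomorphism of the full algebras. So there is an isomorphism $\iota\colon M^N\to M$ sending $(y,\ldots,y)$ to $y$ for all $y\in F$. Set $\theta(w)=\iota w\iota^{-1}$.
\end{proof}

Until the proof of Theorem \ref{thm:main}, fix a countable admissible group $\Gamma$. Let $e$ be the exponent of $\Gamma$ if $\Gamma$ is bounded, and let $e=0$ otherwise. Given $N>0$, set $\Lambda_N=\Gamma\times(\Z/e\Z)^N$. We view an element of $\Hom(\Lambda_N,G)$ as a tuple $(\pi,s_1,\ldots,s_N)$, where $\pi\in\Hom(\Gamma,G)$, the $s_i\in G$ commute with each other and with $\pi(\Gamma)$, and $s_i^e=1$.

The next lemma brings the $s_i$ back into $\pi(\Gamma)$. Restriction maps are used in a similar way in \cite{MT} to study centralizers of generic actions of torsion-free groups.

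\begin{lemma}\label{lem:transfer}
Suppose $O\seq\Hom(\Lambda_N,G)$ is open and its projection to $\Hom(\Gamma,G)$ is dense. Then
\[
O^*=\{\pi:(\pi,\pi(\beta_1),\ldots,\pi(\beta_N))\in O\text{ for some }\beta_1,\ldots,\beta_N\in\Gamma\}
\]
is open and dense in $\Hom(\Gamma,G)$.
\end{lemma}
\begin{proof}
Clearly $O^*$ is open. Fix a nonempty open set $U\seq\Hom(\Gamma,G)$. The set $O'$ of tuples in $O$ whose first entry lies in $U$ is open and nonempty. Let $W\seq\Lambda_N\backslash\{0\}$ be given by Theorem \ref{thm:kernel} for $O'$.

Each $\bar\beta\in\Gamma^N$ defines a homomorphism $p_{\bar\beta}\colon\Lambda_N\to\Gamma$ by $p_{\bar\beta}(\gamma,\bar k)=\gamma+\sum_i k_i\beta_i$. Given $w=(\gamma,\bar k)\in W$, let $B_w=\{\bar\beta:p_{\bar\beta}(w)=0\}$. If $\bar k=0$ then $\gamma\neq0$, and so $B_w$ is empty. Otherwise, some $k_i$ is nonzero in $\Z/e\Z$. Then $k_i\Gamma$ is nontrivial, hence infinite, and so the kernel of $\bar\beta\mapsto\sum_i k_i\beta_i$ has infinite index in $\Gamma^N$. The set $B_w$ is empty or a coset of this kernel.

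By B.~H.~Neumann's lemma \cite{Ne}, no group is covered by finitely many cosets of subgroups of infinite index. So we may choose $\bar\beta$ outside every $B_w$, which means that $\ker p_{\bar\beta}$ is disjoint from $W$. Thus there is $(\pi,s_1,\ldots,s_N)\in O'$ with kernel $\ker p_{\bar\beta}$. The $i$th generator of $(\Z/e\Z)^N$ has the same image under $p_{\bar\beta}$ as $(\beta_i,0)$, and so $s_i=\pi(\beta_i)$. Therefore $\pi\in U\cap O^*$.
\end{proof}

\begin{proposition}\label{prop:approx}
For generic $\pi\in\Hom(\Gamma,G)$, the following hold for all $h\in H_\pi$, all integers $j,n,N>0$, and all $\eps>0$.
\begin{enumerate}[$(a)$]
\item There are $h_1,\ldots,h_N\in H_\pi$ such that
\[
\Big\|h-\sum_{i=1}^N h_i\Big\|_j<\eps\quad\text{and}\quad\|kh_i\|_j<\frac{\|kh\|_j}{N}+\eps\quad(1\leq i\leq N,\ 1\leq k\leq n).
\]
\item If $\Gamma$ is unbounded, then there is $r\in H_\pi$ such that $\|r\|_j<\frac1n\|h\|_j+\eps$ and $\|h-nr\|_{j+1}<\eps$.
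\item There is $k>0$ such that $\|kh\|_j<k\eps$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $h,h'\in H_\pi$ and $k>0$, we have $\big|\|kh\|_j-\|kh'\|_j\big|\leq k\|h-h'\|_j$. Since $\pi(\Gamma)$ is dense in $H_\pi$, it is therefore enough to consider rational $\eps$ and elements $h=\pi(\gamma)$, with $\gamma\in\Gamma$. This leaves countably many conditions. So we fix $\gamma,j,n,N,\eps$, and show that each statement holds on a dense open set of $\pi$.

Part $(a)$. Let $O$ be the open set of tuples $(\pi,s_1,\ldots,s_N)\in\Hom(\Lambda_N,G)$ for which the displayed inequalities hold with $h=\pi(\gamma)$ and $h_i=s_i$. By Lemma \ref{lem:transfer}, it suffices to show that $O$ has dense projection.

Fix $\pi\in\Hom(\Gamma,G)$ and finite sets $E\seq\Gamma$ and $F\seq M$, with $0,\gamma,\ldots,n\gamma\in E$ and $F_j\seq F$. Apply Lemma \ref{lem:power} to $N$ and the finite set $\pi(E)F$, and define
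\[
\pi'(\beta)=\theta(\pi(\beta),\ldots,\pi(\beta))\qquad(\beta\in\Gamma).
\]
Then $\pi'(\beta)y=\pi(\beta)y$ for all $\beta\in E$ and $y\in F$. So $\pi'$ lies in any prescribed neighborhood of $\pi$ once $E$ and $F$ are large enough, and $\|\pi'(k\gamma)\|_j=\|\pi(k\gamma)\|_j$ for $1\leq k\leq n$. Let $s_i=\theta(1,\ldots,1,\pi(\gamma),1,\ldots,1)$, with $\pi(\gamma)$ in position $i$. These elements commute with each other and with $\pi'(\Gamma)$, they satisfy $s_i^e=1$, and their product is $\pi'(\gamma)$. By Lemma \ref{lem:power}$(b)$, $\|s_i^k\|_j=\frac1N\|\pi(k\gamma)\|_j$. Thus $(\pi',s_1,\ldots,s_N)\in O$.

Part $(b)$. Here $e=0$. Let $O$ be the open set of pairs $(\pi,s)\in\Hom(\Lambda_1,G)$ for which the two inequalities hold with $h=\pi(\gamma)$ and $r=s$. Given $\pi$, construct $\theta$ and $\pi'$ as above, but with $n$ coordinates. Let $\tau$ be an $n$-cycle and set $s=\theta\big((\pi(\gamma),1,\ldots,1)\tau\big)$. Since $\pi(\Gamma)$ is abelian and $\tau$ commutes with diagonal tuples, $s$ commutes with $\pi'(\Gamma)$. Moreover $s^n=\pi'(\gamma)$, and $\|s\|_j=\frac1n\|\pi'(\gamma)\|_j$ by Lemma \ref{lem:power}$(b)$. Thus $(\pi',s)\in O$, and we again apply Lemma \ref{lem:transfer}.

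Part $(c)$. The set of $\pi$ such that $\|\pi(k\gamma)\|_j<k\eps$ for some $k>0$ is open, and contains every $\pi$ with bounded orbits on $M$. If $G=\Aut(\mu)$ then $M$ itself is bounded. If $G=\Isom(\U)$ then such $\pi$ are dense, by Theorem \ref{thm:kernel} applied to the trivial subgroup of $\Gamma$.
\end{proof}

Next, we replace these approximate statements by exact ones. Given an element $h\in G$ of finite order, let $|h|_j=\max\{\|x\|_j:x\in\langle h\rangle\}$.

\begin{proposition}\label{prop:exact}
Suppose $\pi$ satisfies the conclusion of Proposition \ref{prop:approx}, and let $H=H_\pi$.
\begin{enumerate}[$(a)$]
\item Assume $\Gamma$ is unbounded. For any $h\in H$, integers $j,n>0$, and $\eps>0$, there is $r\in H$ such that $nr=h$ and $\|r\|_j<\frac1n\|h\|_j+\eps$.
\item The elements of finite order are dense in $H$.
\item For any $h\in H$ of finite order and integers $j,N>0$, there are $h_1,\ldots,h_N\in H$ of finite order such that $h=h_1+\ldots+h_N$ and $|h_i|_j\leq\frac1N(|h|_j+1)$ for all $i$.
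\end{enumerate}
\end{proposition}
\begin{proof}
Part $(a)$. Let $\eps_k=2^{-k-2}\eps$ and $h_0=h$. Using Proposition \ref{prop:approx}$(b)$, recursively choose $r_k\in H$, for $k\geq0$, such that, setting $h_{k+1}=h_k-nr_k$,
\[
\|r_k\|_{j+k}<\tfrac1n\|h_k\|_{j+k}+\eps_k\quad\text{and}\quad\|h_{k+1}\|_{j+k+1}<\eps_k.
\]
Then $h_k\to0$, and $\|r_k\|_{j+k}<\eps_{k-1}+\eps_k$ for $k\geq1$. So the partial sums $g_k=r_0+\ldots+r_k$ are Cauchy with respect to every $\|\cdot\|_i$. Since the $g_k$ commute, for $y\in F_i$ both $d(g_ky,g_ly)$ and $d(g_k^{-1}y,g_l^{-1}y)$ are at most $\|g_k-g_l\|_i$. It follows that the isometries $g_k$ and their inverses converge pointwise on $M$. As $H$ is closed in $\Isom(M)$, the $g_k$ converge to some $r\in H$. We have $nr=\lim_k(h-h_{k+1})=h$, and
\[
\|r\|_j\leq\sum_{k\geq0}\|r_k\|_{j+k}<\tfrac1n\|h\|_j+2\sum_{k\geq0}\eps_k=\tfrac1n\|h\|_j+\eps.
\]

Part $(b)$. If $\Gamma$ is bounded then $eH=\{0\}$. Otherwise, fix $h\in H$, $j>0$, and $\eps>0$. By Proposition \ref{prop:approx}$(c)$, there is $n>0$ such that $\|nh\|_j<n\eps$. By part $(a)$, there is $r\in H$ with $nr=nh$ and $\|r\|_j<2\eps$. Then $h-r$ has finite order and is within $2\eps$ of $h$ with respect to $\|\cdot\|_j$.

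Part $(c)$. Fix $n>0$ with $nh=0$, taking $n=e$ if $\Gamma$ is bounded. Fix $\eps>0$ with $(1+2nN)\eps\leq\frac1N$, and let $h'_1,\ldots,h'_N$ be given by Proposition \ref{prop:approx}$(a)$. Since $nh=0$, we have $\|nh_i'\|_j<\eps$. So there are $r_i\in H$ such that $nr_i=nh'_i$ and $\|r_i\|_j<2\eps$. Indeed, we take $r_i=0$ if $\Gamma$ is bounded, and use part $(a)$ otherwise. Define
\[
h_i=h'_i-r_i\quad(i<N),\qquad h_N=h-\sum_{i<N}h_i.
\]
Then $h=\sum_i h_i$, and $nh_i=0$ for all $i\leq N$. Since $h_N-h'_N=(h-\sum_{i\leq N}h'_i)+\sum_{i<N}r_i$, we have $\|h_i-h'_i\|_j<2N\eps$ for all $i\leq N$. Therefore, for $1\leq k\leq n$,
\[
\|kh_i\|_j\leq\|kh'_i\|_j+2nN\eps\leq\frac{|h|_j}{N}+\eps+2nN\eps\leq\frac{|h|_j+1}{N}.\qedhere
\]
\end{proof}

The last ingredient is the bounded differences inequality.

\begin{fact}[McDiarmid \cite{Mc}]\label{fact:McD}
Let $f$ be a real-valued function on a product of $L$ finite probability spaces. Suppose that changing one coordinate changes $f$ by at most $c>0$. Then, for $t\geq0$, each of the events $f\geq\mathbb Ef+t$ and $f\leq\mathbb Ef-t$ has probability at most $\exp(-2t^2/(Lc^2))$.
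\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part $(a)$. Let $\pi$ satisfy the conclusion of Proposition \ref{prop:approx}, and let $H=H_\pi$. By Proposition \ref{prop:exact}$(b)$, there is a dense sequence $(t_j)_{j>0}$ in $H$ consisting of elements of finite order. We construct finite subgroups $K_j$, starting with $K_0=\{0\}$.

Given $K_{j-1}$, let $A$ be the finite group $K_{j-1}+\langle t_j\rangle$, and let $D=\max_{a\in A}\|a\|_j$. Choose an integer $N\geq j|A|(D+1)^2$, and set $c=(D+1)/N$ and $L=N|A|$. Note that $Lc^2\leq 1/j$. By Proposition \ref{prop:exact}$(c)$, each $a\in A$ is a sum of $N$ elements $x$ of finite order with $|x|_j\leq c$. Let $C_1,\ldots,C_L$ list the cyclic groups generated by all of these summands, and define
\[
K_j=C_1+\ldots+C_L.
\]
Then $K_j$ is a finite group containing $K_{j-1}$ and $t_j$. In particular, $\bigcup_jK_j$ is dense in $H$.

Fix a nonempty set $S\seq K_j$ and $\eps>0$. Define $f(x)=\min_{s\in S}\|x-s\|_j$ on $K_j$, and let $\alpha$ be the mean of $f$. The addition map $C_1\times\ldots\times C_L\to K_j$ is a surjective homomorphism, and so it sends the uniform measure to $m_j$. Changing the $i$th coordinate changes the sum by an element of $C_i$, and thus changes $f$ by at most $c$. Since $f$ vanishes on $S$, Fact \ref{fact:McD} gives
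\[
m_j(S)\leq\exp(-2j\alpha^2)\quad\text{and}\quad m_j(\{f\geq\eps\})\leq\exp\big(-2j\max\{\eps-\alpha,0\}^2\big).
\]
Since $\alpha^2+\max\{\eps-\alpha,0\}^2\geq\eps^2/2$, the product of these two measures is at most $\exp(-j\eps^2)$.

Now let $V$ be a neighborhood of $0$ in $H$, and choose $i$ and $\eps$ such that $V$ contains $\{x\in H:\|x\|_i<\eps\}$. For $j\geq i$ and $S,f$ as above, $K_j\backslash(S+V)\seq\{f\geq\eps\}$. Altogether,
\[
m_j(S)\cdot m_j\big(K_j\backslash(S+V)\big)\leq\exp(-j\eps^2)
\]
for all $j\geq i$ and all $S\seq K_j$. So $H$ is a L\'evy group.

Part $(b)$. Suppose $n\Gamma$ is finite and contains some $\gamma\neq0$. The set of $\pi$ with $\gamma\notin\ker\pi$ is open, and it is dense by Theorem \ref{thm:kernel} applied to the trivial subgroup. For such $\pi$, the continuous homomorphism $h\mapsto nh$ maps $H_\pi$ onto the nontrivial finite group $\pi(n\Gamma)$. Its kernel $V$ is a proper open subgroup of finite index. Let $K_1\leq K_2\leq\ldots$ be any compact subgroups with dense union, and set $S_j=K_j\cap V$. For large $j$, we have $[H_\pi:V]^{-1}\leq m_j(S_j)\leq\frac12$, while $(S_j+V)\cap K_j=S_j$. So $H_\pi$ is not a L\'evy group.
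\end{proof}

\section{Actions with Prescribed Kernels}\label{sec:kernel}

In this section, we prove Theorem \ref{thm:kernel}. Fix a countable abelian group $\Lambda$, an open set $O\seq\Hom(\Lambda,G)$, and $\rho_0\in O$. Choose $\eps>0$, a finite set $E=-E\seq\Lambda$ containing $0$, and a nonempty finite set $F\seq M$, such that $O$ contains every $\rho$ satisfying
\begin{equation}\label{eq:near}
d(\rho(a)y,\rho_0(a)y)<\eps\quad\text{for all $a\in E$ and $y\in F$.}
\end{equation}
Given a subgroup $\Delta\leq\Lambda$, we write $Q=\Lambda/\Delta$, and $\bar a$ for the image of $a\in\Lambda$ in $Q$.

We begin with $G=\Isom(\U)$. The plan is to copy finitely many distances from $\rho_0$ onto a labeled graph with a free action of $Q$, and then pass to the minimal-path metric. Adding a small constant to each label ensures that a short path has few edges.

\begin{definition}\label{def:graph}
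Assume $G=\Isom(\U)$, and let $\eta=\eps/3$.
\begin{enumerate}[(1)]
\item Given $y,z\in F$ and $a\in E+E$, set $\ell(y,a,z)=d(y,\rho_0(a)z)+\eta$. Note that $\ell(y,a,z)=\ell(z,-a,y)$.
\item Let $D$ be the largest value of $\ell$, and fix an integer $k$ with $k\eta\geq D$. Let $W$ be the set of nonzero elements of $\Lambda$ which are sums of $2k$ elements of $E$.
\item Given $\Delta\leq\Lambda$, let $Y_\Delta=Q\times F$. For all $q\in Q$, $a\in E+E$, and $y,z\in F$, join $(q,y)$ to $(q+\bar a,z)$ by an edge of length $\ell(y,a,z)$. Loops and parallel edges are allowed.
\item Given $u,v\in Y_\Delta$, let $\delta(u,v)$ be the minimum of $D$ and the lengths of all paths from $u$ to $v$.
\end{enumerate}
\end{definition}

Every edge has length at least $\eta$, and so $\delta$ is a bounded metric on $Y_\Delta$. Translation in the first coordinate is a free isometric action of $Q$.

\begin{lemma}\label{lem:path}
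If $\Delta\cap W=\emptyset$ then, for all $a,b\in E$ and $y,z\in F$,
\[
d(\rho_0(a)y,\rho_0(b)z)\leq\delta\big((\bar a,y),(\bar b,z)\big)\leq d(\rho_0(a)y,\rho_0(b)z)+\eta.
\]
\end{lemma}
\begin{proof}
Let $t=d(\rho_0(a)y,\rho_0(b)z)$. The two vertices are joined by an edge of length $\ell(y,b-a,z)=t+\eta$. This proves the second inequality, and shows that $t<D$.

If the first inequality fails, then there is a path from $(\bar a,y)$ to $(\bar b,z)$ of length less than $t$. Let its edges be given by the triples $(y_{i-1},a_i,y_i)$, for $1\leq i\leq r$, where $y_0=y$ and $y_r=z$. Since $r\eta<D\leq k\eta$, we have $r<k$. The element $a+a_1+\ldots+a_r-b$ lies in $\Delta$ and is a sum of $2k$ elements of $E$, and so it is $0$. Therefore the points $p_i=\rho_0(a+a_1+\ldots+a_i)y_i$ satisfy $p_0=\rho_0(a)y$ and $p_r=\rho_0(b)z$. By the triangle inequality,
\[
t\leq\sum_{i=1}^r d(p_{i-1},p_i)\leq\sum_{i=1}^r\ell(y_{i-1},a_i,y_i)<t,
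\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel} for $\Isom(\U)$]
Let $W$ be as in Definition \ref{def:graph}, and suppose $\Delta\cap W=\emptyset$. By Fact \ref{fact:KU}, there are $\rho\in\Hom(\Lambda,G)$, factoring through $Q$, and an isometric embedding $\iota\colon Y_\Delta\to\U$ such that $\rho(a)\iota(q,y)=\iota(q+\bar a,y)$. Since $Q$ acts freely on $Y_\Delta$, the kernel of $\rho$ is $\Delta$. Since $\rho$ has a bounded orbit, all of its orbits are bounded. It remains to find a conjugate of $\rho$ in $O$.

Let $Y_0=\{(\bar a,y):a\in E,\ y\in F\}$ and $P=\rho_0(E)F$. On the disjoint union $Y_0\sqcup P$, keep the metrics $\delta$ and $d$ on the two parts, and let the distance between $u\in Y_0$ and $p\in P$ be
\[
\min_{a\in E,\ y\in F}\Big(\delta\big(u,(\bar a,y)\big)+\eta+d\big(\rho_0(a)y,p\big)\Big).
\]
This is a metric. Indeed, a route which leaves one part and returns to it pays $2\eta$ for the two crossings, and saves at most $\eta$ by Lemma \ref{lem:path}. So $\iota|_{Y_0}$ extends to an isometric embedding of $Y_0\sqcup P$ into $\U$. After composing with an isometry of $\U$, and conjugating $\rho$ accordingly, we may assume that this embedding is the identity on $P$. Then $d(\iota(\bar a,y),\rho_0(a)y)\leq\eta$ for all $a\in E$ and $y\in F$. Therefore
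\[
d(\rho(a)y,\rho_0(a)y)\leq d\big(\rho(a)y,\rho(a)\iota(\bar 0,y)\big)+d\big(\iota(\bar a,y),\rho_0(a)y\big)\leq2\eta<\eps,
\]
and so $\rho$ satisfies \eqref{eq:near}.
\end{proof}

For $\Aut(\mu)$, we again use that a large finite part of $\Lambda$ survives in $Q$. In place of a shortest path, we select a random base point near the origin of $Q$, and follow $\rho_0$ from there. Selecting the point with the least random label is a standard device, known as min-wise hashing \cite{Br}.

\begin{proof}[Proof of Theorem \ref{thm:kernel} for $\Aut(\mu)$]
Since $\Lambda$ is countable, we may view $\rho_0$ as a measure preserving action on the points of $X$. Since $\Lambda$ is amenable, there is a nonempty finite set $B\seq\Lambda$ such that
\[
|B\cap(B+a)|>(1-\eps)|B\cup(B+a)|\quad\text{for all }a\in E.
\]
Let $W$ be the set of nonzero differences of elements of $B+E$, and suppose $\Delta\cap W=\emptyset$. Then the quotient map to $Q$ is injective on $B+E$.

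Let $(Z,\nu)$ be the product probability space $([0,1]\times X)^Q$, where $[0,1]$ has Lebesgue measure. This space is standard and atomless. Write its points as $z=(\xi_q,x_q)_{q\in Q}$. The shift $(\sigma(a)z)_q=z_{q+\bar a}$ is a measure preserving action of $\Lambda$ with kernel $\Delta$. For almost every $z$, there is a unique $b=b(z)\in B$ minimizing $\xi_{\bar b}$. Define $f\colon Z\to X$ by
\[
f(z)=\rho_0(-b)x_{\bar b},\quad\text{where }b=b(z).
\]
The $x_q$ are independent of the $\xi_q$, and $\rho_0$ preserves $\mu$. So $f$ sends $\nu$ to $\mu$.

Fix $a\in E$. Note that $b(\sigma(a)z)+a$ is the element $c\in B+a$ minimizing $\xi_{\bar c}$. Since $B\cup(B+a)$ injects into $Q$, the minimizer over $B\cup(B+a)$ is uniformly distributed, and so it lies in $B\cap(B+a)$ with probability greater than $1-\eps$. In this event $b(\sigma(a)z)=b(z)-a$, and so $f(\sigma(a)z)=\rho_0(a)f(z)$. It follows that
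\begin{equation}\label{eq:equiv}
\nu\Big(\sigma(a)f^{-1}(A)\ \triangle\ f^{-1}(\rho_0(a)A)\Big)<\eps\quad\text{for all }A\in M.
\end{equation}

Finally, choose an isomorphism $\iota$ from the measure algebra of $(Z,\nu)$ onto $M$ such that $\iota(f^{-1}(A))=A$ for all $A$ in the finite algebra generated by $\rho_0(E)F$. Set $\rho(a)=\iota\sigma(a)\iota^{-1}$. Then $\rho$ has kernel $\Delta$, and \eqref{eq:equiv} shows that $\rho$ satisfies \eqref{eq:near}.
\end{proof}

\end{document}
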